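# TESTING FOR STOCHASTIC TRENDS IN LARGE VECTOR AUTOREGRESSIONS: TRACY–WIDOM LIMIT OF JOHANSEN'S STATISTIC

Claude

*Autonomous unpublished manuscript*

This paper is concerned with Johansen's likelihood ratio test of no cointegration in a Gaussian autoregression of order $k$ whose dimension is proportional to the sample size. The largest squared canonical correlation, suitably centered and scaled, is shown to have the Tracy–Widom limit, and the leading correlations converge jointly to the Airy$_1$ process. These limits were known for a circular modification of the test, and only when the true short-run coefficients vanish. We obtain them for the original test, and we allow stable short-run dynamics of bounded rank. This also proves a conjecture of Bykhovskaya and Gorin on the modified test. The proofs replace the lag matrix by a circulant and treat the boundary correction as one additional series.

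**1. Introduction.** Whether several trending series share their trends is an old question in time series analysis. It is usually posed in the model

$$\Delta X_t=\Pi X_{t-1}+\mu+\sum_{1\le i\le k-1}\Gamma_i\Delta X_{t-i}+\varepsilon_t,\qquad t=1,\dots,n, \tag{1.1}$$

where $X_t\in R^N$, $\Delta X_t=X_t-X_{t-1}$ and the errors are i.i.d. $N(0,\Lambda)$. Under the hypothesis $\Pi=0$ there are $N$ distinct stochastic trends and no cointegration. Johansen (1988, 1991) showed that the likelihood ratio tests of this hypothesis are functions of the squared partial canonical correlations between $\Delta X_t$ and $X_{t-1}$, and he found their limits for fixed $N$. The resulting tests reject far too often when $N$ is even moderately large [see, e.g., Ho and Sørensen (1996)].

Onatski and Wang (2018) explained this by letting $N$ and $n$ grow proportionally. They proved that the empirical distribution of the squared correlations converges to a Wachter law. For a first order model, Onatski and Wang (2019) proved that the extreme correlations converge to the ends of its support. These results do not provide a null distribution.

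A null distribution was found by Bykhovskaya and Gorin (2022a) for $k=1$, and by Bykhovskaya and Gorin (2022b) for general $k$. They changed the test, by removing from the data the line through the first and last observations and by reading lags modulo $n$. When $\Gamma_1=\dots=\Gamma_{k-1}=0$, they coupled the modified correlations with a Jacobi ensemble and deduced an Airy$_1$ limit. They conjectured that this limit persists for stable $\Gamma_i$ of bounded rank. To our knowledge that conjecture has remained open, as has the limit law of Johansen's own statistic, even for a pure random walk. We settle both questions.

Our starting point is the method of Burman and Shumway (2009). In their study of trend estimation, a matrix of differences is replaced by a circulant from which it differs by a matrix of bounded rank, and the error is controlled by interlacing. Interlacing alone cannot locate the largest correlation, since a perturbation of rank one can create an outlier. We therefore identify the perturbation exactly. It amounts to appending to the circular model one more series, whose increments form a single impulse. An impulse has a flat periodogram, and this will allow us to exchange it for white noise.

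The short-run dynamics are handled by a sufficiency argument in the spirit of Basu (1955). Following Bykhovskaya and Gorin, we replace the circulant by a random orthogonal matrix. The canonical correlations are then independent of the statistics that are sufficient for the $\Gamma_i$.

Section 2 states the main results, first for the modified correlations and then for Johansen's. Section 3 describes the resulting test. All proofs are in the Appendix.

**2. The main results.** The data are $X_0,\dots,X_n$. The initial values $X_0,\Delta X_0,\dots,\Delta X_{2-k}$ are nonrandom, and $\Lambda$ is positive definite. We consider three sets of squared sample canonical correlations, each listed in decreasing order.

For $t=k,\dots,n$, regress $\Delta X_t$ and $X_{t-1}$ on a constant and $\Delta X_{t-1},\dots,\Delta X_{t-k+1}$. The squared canonical correlations between the two sets of residuals are denoted by $\lambda_1,\dots,\lambda_N$. These are Johansen's correlations for the model with an unrestricted constant. If $X_{t-1}$ is replaced by $(X_{t-1}',t)'$, we get his correlations $\lambda_1^*,\dots,\lambda_N^*$ for the model with a restricted trend [Johansen (1995)].

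The modified correlations $\tilde\lambda_1,\dots,\tilde\lambda_N$ are computed in the same way as the $\lambda_i$ with three changes. All of $t=1,\dots,n$ are used, the lags of $\Delta X_t$ are read modulo $n$, and $X_{t-1}$ is replaced by
$$\tilde X_t=X_{t-1}-(t-1)(X_n-X_0)/n .$$

Let $\gamma(z)=I-\sum_i\Gamma_iz^i$ and $\beta=\gamma(1)^{-1}\mu$. Throughout, $k$ is fixed, $\Pi=0$ and $N\to\infty$. The parameters may change with $N$, subject to the following conditions for some constant $C_0$:

$$
\begin{aligned}
&\text{(a)}\quad k+1+1/C_0\le n/N\le C_0;\\
&\text{(b)}\quad \operatorname{rank}\Gamma_i\le C_0\ \text{ and }\ \|\Lambda^{-1/2}\Gamma_i\Lambda^{1/2}\|\le C_0;\\
&\text{(c)}\quad \det\gamma(z)\ne0\ \text{ for } |z|<1+1/C_0;\\
&\text{(d)}\quad \|\Lambda^{-1/2}\Gamma_i(\Delta X_j-\beta)\|\le C_0\ \text{ for } 2-k\le j\le0 .
\end{aligned}\tag{2.1}
$$

With $q=n/N-k$, put

$$\lambda_\pm=\frac{\big(\sqrt{2(q+1)}\pm\sqrt q\big)^2}{(q+2)^2},\qquad
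\kappa=\left\{\frac{2\lambda_+(1-\lambda_+)}{(q+2)\sqrt{\lambda_+-\lambda_-}}\right\}^{2/3}. \tag{2.2}$$

Under (2.1a), $\lambda_+$ stays away from 0 and 1.

We write $\mathfrak a_1>\mathfrak a_2>\cdots$ for the Airy$_1$ point process, the limit of the largest eigenvalues of the Gaussian orthogonal ensemble. Each $\mathfrak a_i$ has a continuous distribution, and that of $\mathfrak a_1$ is the Tracy–Widom law $F_1$. For $h\ge 2m$, the Jacobi ensemble $\mathcal J(m,h)$ is the law on $1>x_1>\dots>x_m>0$ with density proportional to

$$\prod_{i}x_i^{m/2-1}(1-x_i)^{(h-2m-1)/2}\prod_{i<j}(x_i-x_j).$$

2.1. *The modified correlations.* The first result shows that short-run dynamics of bounded rank have little effect on any of the modified correlations.

THEOREM 1. *Assume (2.1) and let $\epsilon>0$. The modified correlations can be coupled with a vector $x$ having the law $\mathcal J(N,n-1-(k-1)N)$ in such a way that*

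$$\mathbb P\Big(\max_{1\le i\le N}|\tilde\lambda_i-x_i|\le N^{-1+\epsilon}\Big)\to1 .$$

*In particular, for every fixed $j$, the vector $\{N^{2/3}(\tilde\lambda_i-\lambda_+)/\kappa\}_{i\le j}$ converges in law to $\{\mathfrak a_i\}_{i\le j}$.*

REMARK 1. The case $\Gamma_1=\dots=\Gamma_{k-1}=0$ is the theorem of Bykhovskaya and Gorin (2022b). Their conjecture concerns stable models of bounded rank in which $\Lambda$, $\Lambda^{-1}$, $\Gamma_i$, $\Gamma_i\mu$ and the initial terms $\Gamma_i\Delta X_j$ are bounded. These bounds imply (2.1b) and (2.1d), since $\beta-\mu=\gamma(1)^{-1}\sum_i\Gamma_i\mu$.

2.2. *Johansen's correlations.* The next theorem is our main result.

THEOREM 2. *Assume (2.1). For every fixed $i$,*

$$\lambda_i-\tilde\lambda_i=o_P(N^{-2/3})\qquad\text{and}\qquad\lambda_i^*-\tilde\lambda_i=o_P(N^{-2/3}).$$

*Consequently, for every fixed $j$,*

$$\{N^{2/3}(\lambda_i-\lambda_+)/\kappa\}_{i\le j}\to\{\mathfrak a_i\}_{i\le j}\quad\text{in law},$$

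*and the same holds for the $\lambda_i^*$.*

Once the largest correlation is known to stay below one, interlacing gives an expansion of the trace statistic.

THEOREM 3. *Assume (2.1). For every $\epsilon>0$,*

$$-\sum_{1\le i\le N}\log(1-\lambda_i)=\sum_{1\le j\le N}\log\Big(1+\frac{2N}{n-kN-j}\Big)+O_P(N^\epsilon),$$

*and the same holds for the $\lambda_i^*$.*

REMARK 2. When $k=1$, only (2.1a) is needed. Theorem 2 then applies to every Gaussian random walk, whatever its drift, starting point and nonsingular covariance matrix. This differs from the theory for fixed $N$, where the limit of $\lambda_1$ depends on whether a drift is present.

REMARK 3. We do not treat non-Gaussian errors, short-run matrices of growing rank, regressions without an unrestricted constant, or hypotheses of positive cointegration rank. Theorem 3 does not give a limit law for the trace statistic.

**3. Critical values.** Let $f_\alpha$ be the upper $\alpha$ quantile of $F_1$. By Theorem 2, the test that rejects $\Pi=0$ when

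$$\lambda_1>\lambda_++\kappa N^{-2/3}f_\alpha \tag{3.1}$$

has asymptotic size $\alpha$. The theorem applies to every sequence of parameters satisfying (2.1), so the convergence is uniform over these parameters. Johansen's maximum eigenvalue statistic is an increasing function of $\lambda_1$. Thus (3.1) is his test with a new critical value, and this value involves only $n$, $N$ and $k$.

For example, let $N=100$, $n=600$ and $k=2$. Then $\lambda_+=0.740$, $\kappa=0.180$ and $f_{0.05}=0.979$, so the critical value for $\lambda_1$ is $0.748$. This is an evaluation of the limit formula only. Corrections of order $1/N$ to the centering are smaller than the scale in (3.1) by just $N^{-1/3}$, and we have not studied their effect in finite samples.

## APPENDIX

We first fix notation and state the results that will be needed. The theorems are proved next, and the lemmas last.

NOTATION 1. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. The orthogonal projection on a subspace $U$ is $P_U$, and $P_U^\perp=I-P_U$. The column space of a matrix $Y$ is $\operatorname{span}Y$. The letters $c,C$ denote positive constants that do not depend on $N$. "With high probability" means with probability tending to one.

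NOTATION 2. Let $H$ be the space of vectors in $R^n$ with sum zero, and let $d=n-1$. The circulant lag matrix $L$ acts on $H$ by $(Lx)_t=x_{t-1}$, with indices modulo $n$. For an orthogonal map $O$ without the eigenvalue 1, let $S_O=O(I-O)^{-1}$. Note that $S_O^{-1}=O'-I$. We write $S=S_L$, so that $x=Su$ means $x_t-x_{t-1}=u_{t-1}$ for all $t$ modulo $n$.

NOTATION 3. Let $\Xi$ be the $n\times N$ matrix with rows $\Delta X_t'$, and let $\bar\xi=(X_n-X_0)/n$. Unless stated otherwise, $Y=P_H\Xi$. The centered impulse is $e=\sqrt n\,P_He_n$, where $e_1,\dots,e_n$ are the coordinate vectors.

All the correlations are unchanged when $X_t$ is multiplied by an invertible matrix. We may therefore assume that $\Lambda=I$ and that every $\Gamma_i$ vanishes outside its leading $r\times r$ block, where $r\le2kC_0$. The blocks allowed by (2.1b) and (2.1c) form a compact set. Hence, for some $\varrho<1$,

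$$\gamma(z)^{-1}=\sum_{l\ge0}\Psi_lz^l,\qquad \log\det\gamma(z)=\sum_{l\ge1}b_lz^l,\qquad \|\Psi_l\|+|b_l|\le C\varrho^l. \tag{A.1}$$

For orthogonal $O$, consider the linear map $\mathcal T_OY=Y-\sum_iO^iY\Gamma_i'$ on matrices. By (A.1), and by diagonalizing $O$,

$$\mathcal T_O^{-1}E=\sum_{l\ge0}O^lE\Psi_l',\qquad \det\mathcal T_O=\exp\Big(\sum_{l\ge1}b_l\operatorname{tr}O^l\Big). \tag{A.2}$$

From now on, $E$ has $N$ independent standard Gaussian columns in $H$, and $g$ is a further independent standard Gaussian vector in $H$.

DEFINITION 1. The circular law $\mathbb P^c$ is the law of $\Xi$ when (1.1) holds with $\Pi=0$ and the lags are read modulo $n$. Under $\mathbb P^c$, we have $Y=\mathcal T_L^{-1}E$, and $Y$ is independent of $\bar\xi$. The last $N-r$ columns of $Y$ are those of $E$. The matrix $[Y,g]$ follows the circular model with $N+1$ series.

DEFINITION 2. For subspaces $U$ and $V$ that contain $Z$, let $\ell_i(U,V\mid Z)$ be the squared singular values of $(P_U-P_Z)(P_V-P_Z)$, in decreasing order. These are the squared partial canonical correlations. They do not decrease when $U$ or $V$ is enlarged.

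DEFINITION 3. Let $O$ be an orthogonal map of $H$ without the eigenvalue 1. Let $Y$ be any matrix with columns in $H$, and let $\mathcal P$ be a subspace of coefficient vectors. Put

$$K=[Y,OY,\dots,O^{k-1}Y],\qquad \mathcal Y=\operatorname{span}[Y,\dots,O^{k-2}Y],$$
$$U=\operatorname{span}K,\qquad Z=O\mathcal Y,\qquad D=(I-O)\mathcal Y,\qquad V=Z+S_OY\mathcal P,$$

with $\mathcal Y=\{0\}$ if $k=1$. We write $\ell_i(O,Y;\mathcal P)=\ell_i(U,V\mid Z)$, and we omit $\mathcal P$ when it is the whole space. Since $S_OD=Z$,

$$U=D+\operatorname{span}Y,\qquad V=S_O(D+Y\mathcal P). \tag{A.3}$$

In particular, $V=S_OU$ when $\mathcal P$ is the whole space.

The next three results are known. The first is the matrix model of Bykhovskaya and Gorin (2022a).

THEOREM 4. *Let $-O$ be uniformly distributed on $SO(h)$, and let $W$ be a fixed subspace of $R^h$ of dimension $m\le h/2$. The squared canonical correlations between $W$ and $(I-O)^{-1}W$ have the law $\mathcal J(m,h)$.*

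The same is true for $W$ and $S_OW$, because $S_O=-(I-O')^{-1}$.

The ensemble $\mathcal J(m,h)$ is also the law of the squared sample canonical correlations of independent Gaussian vectors of dimensions $m$ and $2m-1$, based on $h+m-1$ observations with known zero means [Muirhead (1982), Chapter 11]. Part (a) below is due to Johnstone (2008) for $j=1$. Both parts follow from the edge universality and rigidity theorems of Yang (2022).

THEOREM 5. *Assume (2.1a). Let $x$ have the law $\mathcal J(m,h)$, where $m=N+O(1)$ and $h=n-(k-1)N+O(1)$. Then:*

(a) *For fixed $j$, $\{N^{2/3}(x_i-\lambda_+)/\kappa\}_{i\le j}$ converges in law to $\{\mathfrak a_i\}_{i\le j}$.*

(b) *For every $\epsilon>0$, with high probability $\lambda_+-x_i\ge c(i/N)^{2/3}$ for all $i\ge N^\epsilon$.*

For the following facts, see Meckes and Meckes (2013) and Chapter 5 of Meckes (2019).

THEOREM 6. *Let $O$ be uniformly distributed on $SO(d)$. Then:*

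(a) *For every $\epsilon>0$, with high probability the $j$th smallest eigenangle in $(0,\pi)$ is within $d^{-1+\epsilon}$ of $2\pi j/d$ for all $j$.*

(b) *If $f$ is $a$-Lipschitz for the Frobenius norm, then $\mathbb E\exp(f-\mathbb Ef)\le\exp(Ca^2/d)$.*

We now state the lemmas. The first one identifies the boundary correction.

LEMMA 1. *We have $\tilde\lambda_i=\ell_i(L,Y)$. Let $Z^+$ be the space $Z$ associated with $L$ and $[Y,e]$, and put*

$$U_0=Z^++\operatorname{span}Y,\quad V_0=Z^++\operatorname{span}(SY-\sqrt n\,Se\,\bar\xi'),\quad V_1=Z^++\operatorname{span}[SY,Se].$$

*Then $\lambda_i=\ell_i(U_0,V_0\mid Z^+)$ and $\lambda_i^*=\ell_i(U_0,V_1\mid Z^+)$. Consequently,*

$$\lambda_i\le\lambda_i^*\le\ell_i(L,[Y,e]).$$

The second lemma gives an exactly solvable model for every choice of the $\Gamma_i$. Let $\mathcal O$ be the set of orthogonal maps of $H$ with $\det(-O)=1$, and let $h=d-(k-1)N$.

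LEMMA 2. *Let $O$ be independent of $E$, with density proportional to $1/\det\mathcal T_O$ with respect to the uniform law on $\mathcal O$. Let $Y_O=\mathcal T_O^{-1}E$. Then:*

(a) *$\{\ell_i(O,Y_O)\}_{i\le N}$ has the law $\mathcal J(N,h)$.*

(b) *For a fixed hyperplane $\mathcal P$ of $R^N$, there is a vector $x^-$ with the law $\mathcal J(N-1,h)$ such that $\ell_i(O,Y_O;\mathcal P)\ge x_i^-$ for all $i<N$.*

Lemmas 3–6 refer to the circular law. In Lemmas 3 and 4, $\mathcal P$ is $R^N$ or a fixed hyperplane, and the bounds are uniform in $\mathcal P$.

LEMMA 3. *Let $O=L$. With high probability, all singular values of $K$ lie between $c\sqrt n$ and $C\sqrt n$, and $\|P_V^\perp S\|\le C$.*

LEMMA 4. *For every $\epsilon>0$, the circular model can be coupled with the model of Lemma 2 so that, with high probability,*

$$\max_i|\ell_i(L,Y;\mathcal P)-\ell_i(O,Y_O;\mathcal P)|\le N^{-1+\epsilon}.$$

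The next two lemmas show that the impulse can be exchanged for white noise.

LEMMA 5. *Let $B=B(Y)$ be a linear map of $H$ such that $B(RY)=RB(Y)R'$ for every orthogonal $R$ commuting with $L$. Then both $e'Be$ and $g'Bg$ equal $\operatorname{tr}B+O_P(1)\|B\|_F$.*

LEMMA 6. *Fix $s\in R$ and let $\lambda=\lambda_++s\kappa N^{-2/3}$. With high probability,*

$$\#\{i:\ell_i(L,[Y,e])>\lambda\}=\#\{i:\ell_i(L,[Y,g])>\lambda\}.$$

The last lemma takes us back to the true law $\mathbb P$ of $\Xi$.

LEMMA 7. (a) *If $\mathbb P^c(\mathcal A_n)\to0$, then $\mathbb P(\mathcal A_n)\to0$.*

(b) *The difference $\mathbb P(\mathcal A)-\mathbb P^c(\mathcal A)$ tends to zero uniformly over events $\mathcal A$ that are invariant under cyclic shifts of the rows of $\Xi$.*

PROOF OF THEOREM 1. Under $\mathbb P^c$, the coupling follows from Lemmas 1, 2(a) and 4. The vector $\{\ell_i(L,Y)\}$ is invariant under cyclic shifts of the rows. By Lemma 7(b), its laws under $\mathbb P$ and $\mathbb P^c$ are at total variation distance $o(1)$, so the coupling also exists under $\mathbb P$. The last assertion follows from Theorem 5(a). $\square$

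PROOF OF THEOREM 2. By Lemma 7(a) and Theorem 1, it is enough to prove the first display of the theorem under $\mathbb P^c$. Fix $i$. Let $\mathcal P$ be the hyperplane orthogonal to $\bar\xi$. It is independent of $Y$, so we may condition on it. Write

$$\ell_i^-=\ell_i(L,Y;\mathcal P),\qquad \ell_i^+=\ell_i(L,[Y,e]),$$

and let $U,V,Z$ be the spaces that define $\ell_i^-$. We first show that

$$\lambda_i\ge\ell_i^--O_P(1/n). \tag{A.4}$$

Let $v_1,\dots,v_i$ be the leading orthonormal canonical vectors in $U\cap Z^\perp$. We choose their coefficients as functions of the inner products among the columns of $K$ and $SY$, so that they become $Rv_1,\dots,Rv_i$ when $Y$ is replaced by $RY$ as in Lemma 5. Let $v$ be a unit vector in their span. The choice of $\mathcal P$ gives $V\subset V_0$, and hence

$$\|P_{V_0}^\perp v\|^2\le\|P_V^\perp v\|^2\le1-\ell_i^-. \tag{A.5}$$

Let $G(y)$ be the Gram matrix of the vectors $P_Z^\perp L^ly$, $1\le l\le k-1$. Lemma 3, applied to $[Y,g]$, shows that $G(g)\ge cnI$ with high probability. Lemma 5 gives $G(e)-G(g)=O_P(\sqrt n)$. Thus $\|G(e)^{-1}\|=O_P(1/n)$.

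Next apply Lemma 5 to $B=L^{-l}(\sum_{j\le i}v_jv_j')L^l$. It gives $\sum_{j\le i}(v_j'L^le)^2=O_P(1)$. Since $v$ is orthogonal to $Z$,

$$\|P_{Z^+}v\|^2\le\|G(e)^{-1}\|\sum_{1\le l\le k-1}\sum_{j\le i}(v_j'L^le)^2=:\eta=O_P(1/n),$$

with $\eta=0$ if $k=1$.

When $\eta<1$, the vectors $P_{Z^+}^\perp v_j$ span an $i$-dimensional subspace of $U_0\cap(Z^+)^\perp$. The Courant–Fischer theorem, Lemma 1 and (A.5) now give $1-\lambda_i\le(1-\ell_i^-)/(1-\eta)$. This proves (A.4). Together with Lemma 1, we have

$$\ell_i^--O_P(1/n)\le\lambda_i\le\lambda_i^*\le\ell_i^+,\qquad \ell_i^-\le\tilde\lambda_i. \tag{A.6}$$

It remains to show that the bounds in (A.6) are close to each other. Let $\xi_N=N^{2/3}(\ell_i^--\lambda_+)/\kappa$, and let $\zeta_N$ be the same transform of either $\ell_i^+$ or $\tilde\lambda_i$. Then $\xi_N\le\zeta_N+o_P(1)$. By Lemmas 2(b) and 4 and Theorem 5(a),

$$\liminf\mathbb P^c(\xi_N>s)\ge\mathbb P(\mathfrak a_i>s)\qquad\text{for every }s.$$

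Also, $\zeta_N$ converges in law to $\mathfrak a_i$. For $\tilde\lambda_i$, this follows from Lemmas 2(a) and 4 and Theorem 5(a). For $\ell_i^+$, it follows from the same results applied to $[Y,g]$, together with Lemma 6. Therefore, for every $s$ and every $\delta>0$,

$$\limsup\mathbb P^c(\xi_N\le s<\zeta_N)\le\mathbb P(s-\delta<\mathfrak a_i\le s).$$

The right side tends to zero with $\delta$. Using a finite grid of values of $s$ and the tightness of $\zeta_N$, we conclude that $\zeta_N-\xi_N\to0$ in probability. So all the quantities in (A.6) agree up to $o_P(N^{-2/3})$. $\square$

PROOF OF THEOREM 3. By Lemma 1, the matrices of Definition 2 that produce $\lambda_i$ and $\tilde\lambda_i$ differ by a matrix whose rank is at most a number $\nu$ depending only on $k$. Interlacing of singular values [Theorem 7 in Burman and Shumway (2009)] gives $\lambda_{i+\nu}\le\tilde\lambda_i$ and $\tilde\lambda_{i+\nu}\le\lambda_i$. By Theorems 1 and 2, $\lambda_1$ and $\tilde\lambda_1$ are at most $1-c$ with high probability. Hence

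$$\sum\log(1-\lambda_i)=\sum\log(1-\tilde\lambda_i)+O_P(1)=\sum\log(1-x_i)+O_P(N^\epsilon),$$

with $x$ as in Theorem 1.

The product $\prod(1-x_i)$ is Wilks's statistic. It is distributed as a product of independent beta variables with parameters $(n-kN-j)/2$ and $(2N-1)/2$, $j=1,\dots,N$ [Muirhead (1982), Section 10.5]. The logarithm of the $j$th factor has mean $-\log\{1+2N/(n-kN-j)\}+O(1/N)$ and variance $O(1/N)$. The result follows, and the proof for $\lambda_i^*$ is the same. $\square$

PROOF OF LEMMA 1. We have $\tilde X_t-\tilde X_{t-1}=\Delta X_{t-1}-\bar\xi$ for all $t$ modulo $n$. So the centered matrix with rows $\tilde X_t'$ is $SY$, and the first assertion follows.

Omitting the rows $t=1,\dots,k-1$ from a regression has the same effect as adding the regressors $e_1,\dots,e_{k-1}$. The other variables may then be filled in arbitrarily in these rows, and we fill in the lags cyclically. Since $P_He_l=L^le/\sqrt n$, the space that is regressed out after centering is $Z^+$.

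Next, the centered vector with entries $t=1,\dots,n$ is $-\sqrt n\,Se$, because the two have the same cyclic differences. As $X_{t-1}=\tilde X_t+(t-1)\bar\xi$, the centered matrix with rows $X_{t-1}'$ is $SY-\sqrt n\,Se\,\bar\xi'$. This proves the two identities. The inequalities follow on enlarging $V_0$ to $V_1$, and then $U_0$ to $U_0+\operatorname{span}e$. $\square$

PROOF OF LEMMA 2. For $\Gamma_i=0$, part (a) is due to Bykhovskaya and Gorin (2022b). We need the stronger fact that it holds conditionally on $K$. The reduction used below is related to the Schur algorithm for random orthogonal matrices [Killip and Nenciu (2004)].

Write $Y$ for $Y_O$. By the choice of the law of $O$, the Jacobian cancels, and the joint density of $(O,Y)$ is proportional to

$$\exp\Big(-\tfrac12\Big\|Y-\sum_{1\le i\le k-1}O^iY\Gamma_i'\Big\|_F^2\Big).$$

This is a function of $K$. So the conditional law of $O$ given $K$ is the same as when $O$ is uniform and independent of $Y$. In that case, reveal $Y,OY,\dots,O^{k-1}Y$ in turn. Each step reveals the action of $O$ on vectors that are already known. Hence, given $K$, the map $O$ is uniform among the elements of $\mathcal O$ with the prescribed restriction to $\mathcal Y$.

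Almost surely, 1 is not an eigenvalue of $O$, and $K$ has full column rank. For the second claim, note that $\det K'K$ is analytic in $(O,Y)$ and that $\mathcal O$ is connected. The determinant is nonzero when $O$ is a signed cyclic shift of an orthonormal basis and the columns of $Y$ are basis vectors $k$ steps apart.

For $y\in\mathcal Y$, we have

$$y'(I-O)y=-(Oy)'(I-O)y=\tfrac12\|(I-O)y\|^2.$$

So $D$ meets $\mathcal Y^\perp$ and $Z^\perp$ only at zero. Counting dimensions, each of these two spaces is a complement of $D$. Define $J:Z^\perp\to\mathcal Y^\perp$ by

$$Jw=w+(I-O)y,\qquad y=y(w)\in\mathcal Y.$$

The map $J$ is a function of $K$. Taking norms in $Jw-y=w-Oy$ shows that $J$ is an isometry. Thus $\tilde O=OJ$ is an orthogonal map of $Z^\perp$, and

$$(I-\tilde O)w=(I-O)(Jw-y). \tag{A.7}$$

If $\tilde Ow=w$, then $Jw=y$ lies in $\mathcal Y\cap\mathcal Y^\perp$, and so $w=0$. Therefore 1 is not an eigenvalue of $\tilde O$.

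Given $K$, the map $\tilde O$ is uniform on one of the two components of the orthogonal group of $Z^\perp$. Every orthogonal map with $\det(-\tilde O)=-1$ has the eigenvalue 1. It follows that $-\tilde O$ is uniform on $SO(Z^\perp)$, where $\dim Z^\perp=h$.

Applying $S_O$ to (A.7) gives $S_O(I-\tilde O)w=\tilde Ow-Oy$. Hence

$$P_Z^\perp S_Ou=S_{\tilde O}u\qquad\text{for all }u\in Z^\perp.$$

Let $W_{\mathcal P}=(D+Y\mathcal P)\cap Z^\perp$. This space is a function of $K$ and has the dimension of $\mathcal P$. Moreover, $D+Y\mathcal P=D+W_{\mathcal P}$. By (A.3) and $S_OD=Z$,

$$P_Z^\perp V=S_{\tilde O}W_{\mathcal P},\qquad U\cap Z^\perp\supset W_{\mathcal P}.$$

The inclusion is an equality when $\mathcal P=R^N$. Both parts now follow from Theorem 4, applied conditionally on $K$ to $\tilde O$ and $W_{\mathcal P}$. $\square$

PROOF OF LEMMA 3. With high probability $\|E\|\le C\sqrt n$, and then $\|K\|\le C\sqrt n$ by (A.1) and (A.2).

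For the lower bound, let $p=(p_0',\dots,p_{k-1}')'$ be a unit vector in $R^{kN}$, and put $p(z)=\sum_jp_jz^j$. The vector $Kp$ is Gaussian. The eigenvalues of its covariance matrix are

$$\|\{\gamma(\omega)'\}^{-1}p(\omega)\|^2\ge c\|p(\omega)\|^2,$$

where $\omega$ runs through the $n$th roots of unity other than 1.

Some one-dimensional projection of $p(z)$ is a scalar polynomial with a coefficient of modulus at least $k^{-1/2}$. Write this polynomial as a constant times a product of factors $z-\zeta$ with $|\zeta|\le1$ and $1-z/\zeta$ with $|\zeta|>1$. The constant has modulus at least $2^{-k}k^{-1/2}$. On the unit circle, each factor has modulus at least $c\delta$ outside an arc of length $\delta$. Take $\delta$ to be a small constant and recall that $d\ge(k+1)N$. Then at least $(k+1/2)N$ of the eigenvalues exceed a positive constant. Therefore, for small $t$,

$$\mathbb P^c(\|Kp\|\le2t\sqrt n)\le(Ct)^{(k+1/2)N}.$$

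The unit sphere of $R^{kN}$ has a net of mesh $t/C$ with at most $(3C/t)^{kN}$ points. For a small constant $t$, a union bound shows that the smallest singular value of $K$ exceeds $t\sqrt n$ with high probability.

For the last assertion, consider the vectors of $\mathcal P$ whose first $r$ coordinates vanish. They show that $V$ contains $S\operatorname{span}E_1$, where $E_1$ has at least $N-r-1$ independent standard Gaussian columns. Let $H_0$ be the sum of the $\lfloor N/4\rfloor$ invariant planes of $L$ with the smallest angles. The norm of $S$ on $H_0^\perp$ is at most $C$.

Since $\dim H_0\le N/2$, with high probability the Gaussian matrix $P_{H_0}E_1$ maps onto $H_0$ and has a right inverse of norm at most $C/\sqrt n$. So every $u\in H$ can be written as $u=E_1p+w$, with $w\in H_0^\perp$ and $\|w\|\le C\|u\|$. Then $\|P_V^\perp Su\|\le\|Sw\|\le C\|u\|$. $\square$

PROOF OF LEMMA 4. The coupling through eigenangles is that of Bykhovskaya and Gorin (2022a). By (A.1) and (A.2), the function $f(O)=\log\det\mathcal T_O$ is $C\sqrt d$-Lipschitz. By Jensen's inequality, the density of $O$ is at most $\exp\{-(f-\mathbb Ef)\}$, where the mean refers to the uniform law. Theorem 6(b) shows that this density has a bounded second moment. Hence the conclusion of Theorem 6(a) holds for $-O$.

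Both $O$ and $L$ are direct sums of $\lfloor d/2\rfloor$ plane rotations, together with the eigenvalue $-1$ when $d$ is odd. Conjugate $O$ by an orthogonal map that matches the planes in the order of their angles, and apply the same map to $E$. This changes neither $\ell_i(O,Y_O;\mathcal P)$ nor the conditional law of $E$ given $O$. Put $Y=\mathcal T_L^{-1}E$. With high probability,

$$\delta:=\|O-L\|\le N^{-1+\epsilon/2}.$$

We mark the objects of Definition 3 by the subscripts $O$ and $L$, and we work on the event of Lemma 3. By (A.1) and (A.2), $\|K_O-K_L\|\le C\delta\sqrt n$. Each of $U$, $Z$ and $D+Y\mathcal P$ is the image under $K$ of a subspace of $R^{kN}$ that does not depend on $O$. For the last of these, the subspace is $\{p:\sum_jp_j\in\mathcal P\}$. So the projections on these three spaces change by at most $C\delta$ when $O$ is replaced by $L$.

Now let $x$ be a unit vector in $V_O$. By (A.3), $(O'-I)x$ lies in $D_O+Y_O\mathcal P$, and its norm is at most 2. Hence

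$$(L'-I)x=u+w,\qquad u\in D_L+Y\mathcal P,\qquad\|w\|\le C\delta.$$

Thus $x=Su+Sw$ with $Su\in V_L$, and $\|P_{V_L}^\perp x\|\le C\delta$ by Lemma 3. The spaces $V_O$ and $V_L$ have the same dimension, so $\|P_{V_O}-P_{V_L}\|\le C\delta$. The singular values in Definition 2 therefore differ by at most $C\delta$. $\square$

PROOF OF LEMMA 5. Given $Y$, the form $g'Bg$ has mean $\operatorname{tr}B$ and variance at most $2\|B\|_F^2$.

For the impulse, let $R$ rotate the invariant planes of $L$ through independent uniform angles, and let it multiply the eigenvector for $-1$, if there is one, by a random sign. Take $R$ independent of $Y$. By (A.2), $RY$ has the same law as $Y$. So the joint law of $e'Be$, $\operatorname{tr}B$ and $\|B\|_F$ is unchanged if $e$ is replaced by $\tilde e=R'e$.

The component of $e$ in each plane has squared length 2, and its component along the eigenvector for $-1$ has squared length 1. Thus $\tilde e$ is a sum of independent, bounded, centered blocks, and its covariance is the identity. Expanding in these blocks shows that, given $Y$, the form $\tilde e'B\tilde e$ has mean $\operatorname{tr}B$ and variance at most $C\|B\|_F^2$. $\square$

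PROOF OF LEMMA 6. We count eigenvalues by a Schur complement, as is usual for perturbations of finite rank [see, e.g., Benaych-Georges, Guionnet and Maïda (2011)]. Exchangeability of the series will make it unnecessary to compute the limit of this complement.

Let $\sigma=\sqrt\lambda$, and define on $H\oplus H$

$$M=\begin{pmatrix}\sigma I&-I\\-I&\sigma I\end{pmatrix}.$$

For a matrix $Y_1$ with $m$ columns, let $K$ be as in Definition 3 with $O=L$, and put

$$F(Y_1)=\begin{pmatrix}K&0\\0&SK\end{pmatrix},\qquad A(Y_1)=F(Y_1)'MF(Y_1).$$

Suppose that $K$ has full column rank. The range of $F(Y_1)$ is $U\oplus V$. The compression $M_0(Y_1)$ of $M$ to this range has the eigenvalues $\sigma\pm1$, each $(k-1)m$ times, and $\sigma\pm\ell_i(L,Y_1)^{1/2}$, $i\le m$. So the number of negative eigenvalues of $A(Y_1)$ is

$$(k-1)m+\#\{i:\ell_i(L,Y_1)>\lambda\}. \tag{A.8}$$

Let $Y_1$ be $Y$ or $[Y,g]$, and fix a small $\epsilon>0$. By Lemmas 2 and 4 and Theorem 5(a), with high probability no $\ell_i(L,Y_1)$ is within $N^{-2/3-\epsilon}$ of $\lambda$. By Theorem 5(b), those with $i\ge N^\epsilon$ are at distance at least $c(i/N)^{2/3}$ from $\lambda$. Hence, with high probability,

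$$\|M_0(Y_1)^{-1}\|_F^2\le Cn+CN^{4/3+3\epsilon}+C\sum_{i\ge1}(N/i)^{4/3}\le N^{4/3+4\epsilon}. \tag{A.9}$$

For a vector $y$, order the columns of $F([Y,y])$ so that those involving $y$ come last. The Schur complement of $A(Y)$ in $A([Y,y])$ is the $2k\times2k$ matrix

$$Q(y)=F(y)'\mathcal MF(y),\qquad \mathcal M=M-MF(Y)A(Y)^{-1}F(Y)'M.$$

By (A.9), $\|\mathcal M\|_F\le CN^{2/3+2\epsilon}$ with high probability. The symmetric matrix $\mathcal M$ vanishes on the range of $F(Y)$. So we may replace $S$ by $P_V^\perp S$ in $F(y)$, where $V$ is the space associated with $Y$. By Lemma 3, each entry of $Q(y)$ then has the form $y'By$, where $B$ is as in Lemma 5 and $\|B\|_F\le CN^{2/3+2\epsilon}$ with high probability. It follows that

$$\|Q(e)-Q(g)\|=O_P(N^{2/3+2\epsilon}). \tag{A.10}$$

On the other hand, $Q(g)^{-1}$ is the diagonal block of $A([Y,g])^{-1}$ that belongs to the last series. The last $N+1-r$ series are exchangeable, and their blocks are disjoint. Therefore

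$$\mathbb E\,\frac{\|Q(g)^{-1}\|_F^2}{\|A([Y,g])^{-1}\|_F^2}\le\frac1{N+1-r},$$

where the ratio is taken to be zero if an inverse fails to exist. Since $\|Su\|\ge\|u\|/2$, Lemma 3 shows that the singular values of $F([Y,g])$ are at least $c\sqrt n$ with high probability. By (A.9), we then have $\|A([Y,g])^{-1}\|_F\le CN^{-1/3+2\epsilon}$. Hence

$$\|Q(g)^{-1}\|=O_P(N^{-5/6+2\epsilon}). \tag{A.11}$$

If $\epsilon<1/24$, the product of the bounds (A.10) and (A.11) tends to zero. So, with high probability, $Q(e)$ is nonsingular and has as many negative eigenvalues as $Q(g)$. In particular, $A([Y,e])$ is nonsingular, and the matrix $K$ associated with $[Y,e]$ has full column rank. The number of negative eigenvalues of $A([Y,y])$ is the sum of those of $A(Y)$ and $Q(y)$. The lemma now follows from (A.8). $\square$

PROOF OF LEMMA 7. The two laws coincide if $k=1$, so let $k\ge2$. Let $w$ consist of the first $r$ coordinates of $\Delta X_t-\beta$ at the first $k-1$ and the last $k-1$ time points.

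(a) The density of each law is a Jacobian times the standard Gaussian density of its residuals. The Jacobian is 1 for $\mathbb P$. For $\mathbb P^c$ it is $\exp(n\sum_{l\ge1}b_{nl})$, by (A.2) applied to the cyclic shift on $R^n$, and this tends to 1.

The two sets of residuals differ only in the first $r$ coordinates at the times $t<k$. Let $\rho_n=d\mathbb P/d\mathbb P^c$. By (2.1b) and (2.1d), $\log\rho_n$ is a quadratic polynomial in $w$ with bounded coefficients. By (A.1) and (2.1d), $w$ is bounded in probability under $\mathbb P$. Hence

$$\sup_n\mathbb E^c[\rho_n1\{\rho_n>a\}]=\sup_n\mathbb P(\rho_n>a)\to0\qquad\text{as }a\to\infty. \tag{A.12}$$

This proves part (a).

(b) Let $\bar\rho_n$ be the average of $\rho_n$ over the $n$ cyclic shifts of $\Xi$. The law $\mathbb P^c$ is invariant under these shifts. So $\mathbb P(\mathcal A)=\mathbb E^c[\bar\rho_n1_{\mathcal A}]$ for every invariant event $\mathcal A$, and it is enough to show that $\mathbb E^c|\bar\rho_n-1|\to0$.

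Under $\mathbb P^c$, the vector $w$ is Gaussian. Its covariance matrix is at least $cI$, because $\gamma$ is bounded on the unit circle. By (A.1), its covariance with its own shift by $l$ steps decays geometrically in $\min(l,n-l)$. The correlation between functions of two jointly Gaussian vectors is at most their first canonical correlation [Kolmogorov and Rozanov (1960)]. Consequently, the average of the shifts of $\min(\rho_n,a)$ has variance at most $Ca^2/n$. Letting $n\to\infty$ and then $a\to\infty$, and using (A.12), completes the proof. $\square$
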